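\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\va}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}_0}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}_\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{\textbf{Stability and local uniqueness of steady Poiseuille flows in pipes of arbitrary cross-section for all but finitely many Reynolds numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
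We study the 3D steady Navier-Stokes equations near Poiseuille flow in an infinite pipe with no-slip walls. First, for every smooth simply connected cross-section, we prove that the linearized operator is invertible for all but finitely many Reynolds numbers, and that its inverse grows at most polynomially in the zero viscosity limit. No symmetry is imposed on the pipe or on the perturbation. Next, outside this finite set, we show that Poiseuille flow is stable under small external forces and is isolated among steady solutions, including those which do not decay. These results also hold for every positive shear flow with nonzero wall shear. Finally, we solve Leray's problem in slightly distorted pipes for all but finitely many fluxes, and in particular for every large flux. For multiply connected cross-sections the conclusions hold outside a locally finite set of Reynolds numbers, without the polynomial bound.
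\end{abstract}

\section{Introduction}

Whether a laminar flow persists at large Reynolds number is one of the oldest questions in fluid mechanics. For time-dependent disturbances the answer depends on the flow. Plane Couette flow is linearly stable \cite{Ro}, and so is the flow in a periodic circular pipe at high Reynolds number \cite{CWZ}. On the other hand, a large class of symmetric channel flows is unstable \cite{GGN}, and computations show instability in elongated elliptic pipes \cite{KD}.

In this paper we study the {\it steady} problem, and show that there the answer at large Reynolds number is the same for all smooth simply connected pipes.

Let $D\subset\mathbb R^2$ be a bounded domain with smooth boundary, and let $\Omega=\mathbb R\times D$, with points $(x,y)$, $x\in\mathbb R$, $y\in D$. The basic flow is $\bU=(U(y),0,0)$, where
\begin{equation}\label{U}
U\in C^\infty(\overline D),\qquad U>0\ \text{ in } D,\qquad U=0,\ \ \nabla U\neq0\ \text{ on }\p D.
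\end{equation}
By Hopf's lemma, this includes the {\it Poiseuille flow}, defined by $-\Delta U=1$. We consider
\begin{equation}\label{NS}
\begin{cases}
\bu^\va\cdot\nabla\bu^\va+\nabla P^\va-\va\Delta\bu^\va=-\va\Delta\bU+\mathbf g^\va,\qquad \dv\bu^\va=0,\\[1mm]
\bu^\va|_{\p\Omega}=0,\qquad \int_D u^\va(x,y)\,dy=\int_DU\,dy,
\end{cases}
\end{equation}
where $u^\va$ is the axial component of $\bu^\va$ and $R=1/\va$ is the Reynolds number. The flow $\bU$ solves \eqref{NS} with $\mathbf g^\va=0$. For Poiseuille flow the term $-\va\Delta\bU$ is a pressure gradient, so that $\mathbf g^\va$ is the only external force. Multiplying the velocity by $R$ gives the problem with unit viscosity and flux $R\int_DU$.

The classical motivation is Leray's problem: in a pipe with two straight ends, find a steady flow of given flux which tends to Poiseuille flow in each end. Amick \cite{Am} solved it for small flux. Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions of every flux, but identified their limits only for small flux; see \cite[Chapter XIII]{Ga}. For large flux the energy form of the linearized equations is indefinite. The first question is then whether Poiseuille flow is even locally unique in the straight pipe.

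This question has been studied extensively when there is a stream function. In the 2D strip, Rabier \cite{Ra} proved invertibility of the linearized operator for symmetric perturbations. Sha, Wang and Xie \cite{SWX} obtained uniform stability results for large flux, and Galdi, Gazzola, Korobkov, Ren and Sperone \cite{GGKRS} proved local uniqueness and structural stability for every flux. In the circular pipe, Wang and Xie \cite{WX} proved structural stability under axisymmetric perturbations. Recently, Sha, Wang and Xie \cite{SWX2} showed that bounded axisymmetric solutions without backflow are Hagen-Poiseuille flows. General shear flows in a short 2D channel were treated by Iyer and Zhou \cite{IZ} and by Jiang and Zhou \cite{JZ}. To our knowledge, local uniqueness at large flux has remained open for infinite pipes of general cross-section. In such pipes there is no stream function, and the variables in the cross-section cannot be separated.

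Writing $\bu^\va=\bU+\bu$ with $\bu=(u,v)$, $u\in\mathbb R$, $v\in\mathbb R^2$, we obtain
\begin{equation}\label{rem}
-\Delta\bu+R\,B\bu+\nabla p=R(\mathbf g^\va-\bu\cdot\nabla\bu),\qquad B\bu:=U\p_x\bu+(v\cdot\nabla U,\,0).
\end{equation}
We work in the space
$$\cX=\{\bu\in H^1_0(\Omega)^3\ |\ \dv\bu=0\}$$
with the $H^1$ norm. Its elements have zero flux through each cross-section. The linearized operator $\cA:\cX\to\cX'$ is
$$\langle\cA\bu,\bw\rangle=\int_\Omega\nabla\bu:\nabla\bw+R\,B\bu\cdot\bw .$$

\noindent{\sc Notation:} $\|\cdot\|$ is the norm of $L^2(D)$, and $|\cdot|_{\p D}$ is that of $L^2(\p D)$. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $D$ and $U$ (and on the number $k_0$ of Section 2, where it occurs). We put $[\bu]_t=\|\bu\|_{H^1((t,t+1)\times D)}$. A {\it solution} is a field which is $H^1$ on bounded parts of the pipe, satisfies the boundary, divergence and flux conditions, and satisfies the momentum equation against divergence free $H^1_0$ fields of bounded support.

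\subsection{Main theorems}

Our first result concerns the linearized operator.

\begin{theorem}\label{main1}
Assume \eqref{U}. There is a set $\cE\subset(0,\infty)$ such that $\cA:\cX\to\cX'$ is an isomorphism for every $\va\in(0,\infty)\setminus\cE$, and the following hold.

{\rm(i)} If $D$ is simply connected, then $\cE$ is finite, and there are $\va_0,M_0>0$ such that
\begin{equation}\label{poly}
\|\cA^{-1}\|_{\cX'\to\cX}\le\va^{-M_0}\qquad\text{for }0<\va\le\va_0.
\end{equation}

{\rm(ii)} For any $D$, the set $\cE\cap[\va_1,\infty)$ is finite for every $\va_1>0$.
\end{theorem}

For $\va\notin\cE$ we set
$$\Gamma_\va=(1+R)\big(1+\|\cA^{-1}\|_{\cX'\to\cX}\big),\qquad \sigma_\va=\alpha_0\Gamma_\va^{-2},$$
where $\alpha_0>0$ is a small constant depending only on $D$ and $U$. In the simply connected case, $\sigma_\va$ is bounded below by a fixed power of $\va$ as $\va\to0$. Next we state the stability under external forces.

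\begin{theorem}\label{main2}
Assume \eqref{U} and let $\va\notin\cE$. If $\|\mathbf g^\va\|_{\cX'}\le\sigma_\va$, then \eqref{NS} has exactly one solution with $\|\bu^\va-\bU\|_{\cX}\le2\Gamma_\va\sigma_\va$. It satisfies
$$\|\bu^\va-\bU\|_{\cX}\le2\Gamma_\va\|\mathbf g^\va\|_{\cX'}\le2\alpha_0\va .$$
\end{theorem}

Local uniqueness also holds when no decay is assumed.

\begin{theorem}\label{main3}
Assume \eqref{U}, and let $\va\notin\cE$ and $\mathbf g^\va=0$.

{\rm(i)} If $\bu^\va$ solves \eqref{NS} in $\Omega$ and $\sup_{t\in\mathbb R}[\bu^\va-\bU]_t\le\sigma_\va$, then $\bu^\va=\bU$.

{\rm(ii)} If $\bu^\va$ solves \eqref{NS} in $(0,\infty)\times D$, with no condition on $x=0$, and $\sup_{t\ge0}[\bu^\va-\bU]_t\le\sigma_\va$, then $[\bu^\va-\bU]_t\to0$ exponentially as $t\to\infty$. The analogous statement holds in $(-\infty,0)\times D$.
\end{theorem}

Finally, we consider a distorted pipe $\Theta(\Omega)$, where $\Theta:\overline\Omega\to\mathbb R^3$ is smooth and
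$$\Theta(x,y)=(x,\theta_\pm(y))\qquad\text{for }\pm x\ge1.$$
The two ends may have different cross-sections $\theta_\pm(D)$.

\begin{theorem}\label{main4}
Let $\bU$ be the Poiseuille flow, let $\va\notin\cE$, and assume $\|\Theta-\mathrm{id}\|_{C^2}\le\sigma_\va$. Then the steady Navier-Stokes equations in $\Theta(\Omega)$, with viscosity $\va$, no force and no-slip walls, have a solution of flux $\int_DU$ which differs in each end from the Poiseuille flow of that flux by an $H^1$ field.
\end{theorem}

\begin{remark}
For simply connected $D$, Theorem \ref{main2} applies to all small $\va$ and gives $\bu^\va-\bU\to0$ in $H^1(\Omega)$. This is a counterpart of \cite[Theorem 1.3]{JZ} in three dimensions and for infinite length. Neither concavity nor dynamical stability of $\bU$ is required.
\end{remark}

\begin{remark}
The results are local. We do not solve Leray's problem for large distortions, and the admissible distortion depends on the flux. The proof does not decide for which $D$ and $U$ the set $\cE$ is empty, and it gives no explicit value of $\va_0$ or $M_0$.
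\end{remark}

Let us describe the proof. After a Fourier transform in $x$, with wave number $k$, the system depends on the two quantities $k^2$ and $\Lambda=ikR$. The main difficulty lies in the waves with $k\sim\va$. For these $\Lambda$ is of order one, and no small parameter remains as $\va\to0$. We do not estimate them directly. Instead we treat $\Lambda$ as a complex parameter independent of the real number $k$, and prove that there is no eigenvalue with $\re\Lambda\ge0$ and $|\Lambda|$ large. A steady mode gives a pair of eigenvalues $\pm\Lambda$. If there were infinitely many steady modes, then such a pair, being confined to a bounded set, could be continued analytically to all $k$. This is impossible for large $k$.

The estimate for large $\Lambda$ is proved in Section 2. Its starting point is that $\phi=v\cdot\nabla U$ satisfies a scalar equation of Orr-Sommerfeld type, with errors that contain only one derivative of the pressure in the weak formulation. To this equation we apply the quotient method of Guo and Iyer \cite{GI}, which is also the basis of \cite{JZ}. The wall layer has the thickness $|\Lambda|^{-1/3}$ familiar from \cite{GM,IZ,JZ}. A compactness argument then leaves two equations for the pressure. One is the Rayleigh pressure equation in $D$. The other, \eqref{walleq}, is posed on $\p D$. It is the zero frequency case of an equation derived formally in the theory of vortex-wave interaction; see Smith and Walton \cite{SW} and Hall and Smith \cite{HS}.

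In Section 3 we carry out the continuation argument and solve the linearized system for each Fourier mode. The main theorems are proved in Section 4.

\section{Uniform estimates for the system in the cross-section}

In Sections 2 and 3, functions are complex valued and defined on $D$, and $\nabla,\dv,\Delta$ act in $y$. For $k\ge0$ and $\Lambda\in\mathbb C$ we put
$$\nabla_kw=(kw,\nabla w),\qquad\nabla_k^2=\nabla_k\nabla_k,\qquad\Delta_k=\Delta-k^2,\qquad\cL=\Lambda U-\Delta_k.$$
For a mode $e^{ikx}$ with $k>0$, the linearized system reads
\begin{equation}\label{mode}
\cL u+R\,v\cdot\nabla U+ikp=F_1,\qquad \cL v+\nabla p=F',\qquad iku+\dv v=0,
\end{equation}
with $\Lambda=ikR$ and $u=0$, $v=0$ on $\p D$. Setting $d=iku$, $h=k^2p$, $g=ikF_1$ and $f=F'$, we arrive at
\begin{equation}\label{red}
\begin{cases}
\cL d+\Lambda\,v\cdot\nabla U-h=g,\qquad\cL v+\nabla p=f,\\
d+\dv v=0,\qquad\nabla h=k^2\nabla p,\\
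d|_{\p D}=0,\qquad v|_{\p D}=0.
\end{cases}
\end{equation}
We study \eqref{red} for independent $\Lambda$ and $k\ge0$. Here $p$ is determined only up to a constant, and when $k>0$ we may choose $p=h/k^2$.

Throughout this section $\re\Lambda\ge0$, $|\Lambda|\ge1$, and
$$\delta=|\Lambda|^{-1/3},\qquad\rho=U+\delta,$$
$$N=\|\rho^{-1}\nabla p\|+(1+k)^{-1}\|\rho^{-1}h\|,\qquad
\cF=\delta^{-2}\big(\|g\|+(1+k)\|f\|_{H^1}\big),\qquad M=N+\cF.$$
We take $k_0=0$ if $D$ is simply connected. Otherwise $k_0$ is any fixed positive number. The goal of this section is the following estimate.

\begin{theorem}\label{large}
There is $\Lambda_*\ge1$ such that, if $\re\Lambda\ge0$, $|\Lambda|\ge\Lambda_*$ and $k\ge k_0$, then every smooth solution of \eqref{red} satisfies
\begin{equation}\label{largeest}
N+\|v\|_{H^1}\lesssim\cF.
\end{equation}
\end{theorem}

\subsection{Preparation}

Near $\p D$ we use the arclength $s$ on $\p D$ and the distance $n$ to $\p D$. Let $\boldsymbol\tau(s)$ be the unit tangent, $\mathbf n(s)$ the inner unit normal, and $\lambda(s)=|\nabla U|>0$ the wall shear. Then
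\begin{equation}\label{collar}
U=\lambda n+O(n^2),\qquad\boldsymbol\tau\cdot\nabla U=\lambda'n+O(n^2),\qquad\nabla^2U(\boldsymbol\tau,\mathbf n)=\lambda'+O(n).
\end{equation}

\begin{lemma}
For $w\in H^1(D)$ and $0<t\le1$,
\begin{align}
\|w\|&\lesssim t^{-1}\|Uw\|+\|U\nabla w\|_{L^2(\{U<t\})},\label{H1}\\
\|\rho^{-1}w\|&\lesssim\delta^{-1/2}|w|_{\p D}+t\|\rho^{-1}\nabla w\|+t^{-1}\|w\|.\label{H2}
\end{align}
For $w\in H^1_0(D)$,
\begin{equation}\label{H3}
\|U^{-1}w\|\lesssim\|\nabla w\|,\qquad\|U^{-2}w\|\lesssim\|U^{-1}\nabla w\|.
\end{equation}
\end{lemma}

\begin{proof}
Since $U$ is comparable to the distance to $\p D$, \eqref{H3} consists of Hardy's inequalities. For \eqref{H1}, apply $\int_0^\infty|z|^2dn\le4\int_0^\infty n^2|\p_nz|^2dn$ to the product of $w$ and a cut-off function supported in $\{n<ct\}$, with $c$ small and fixed. For \eqref{H2}, use in $\{n<ct\}$ the bound
$$|w(s,n)-w(s,0)|^2\lesssim n\rho^2\int_0^n\rho^{-2}|\p_nw|^2dn'$$
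together with $\int\rho^{-2}dn\lesssim\delta^{-1}$. In the rest of $D$ we have $U\gtrsim t$, and both estimates are immediate.
\end{proof}

\begin{lemma}
If $w$ is smooth and vanishes on $\p D$, then
\begin{equation}\label{scalar}
\delta^{-3}\|w\|+\delta^{-1}\|\rho^{-1}\nabla_kw\|+\|\rho^{-1}\nabla_k^2w\|\lesssim\|\rho^{-1}\cL w\|.
\end{equation}
\end{lemma}

\begin{proof}
Multiplying $\cL w$ by $\bar w$ and using $\re\Lambda\ge0$, we have
$$\|\nabla_kw\|^2+\delta^{-3}\|\sqrt Uw\|^2\le\sqrt2\,\|\cL w\|\|w\|.$$
By \eqref{H3}, the left side controls $\delta^{-2}\|w\|^2$. Hence $\delta^{-2}\|w\|+\delta^{-1}\|\nabla_kw\|\lesssim\|\cL w\|$. Next,
$$\|\cL w\|^2=\delta^{-6}\|Uw\|^2+\|\Delta_kw\|^2+2(\re\Lambda)\|\sqrt U\nabla_kw\|^2+2\re\Big(\Lambda\int_Dw\,\nabla U\cdot\nabla\bar w\Big),$$
and the last term is $O(\|\cL w\|^2)$. With the $H^2$ estimate for the Dirichlet Laplacian, we obtain
\begin{equation}\label{scalar0}
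\delta^{-3}\|\rho w\|+\delta^{-1}\|\nabla_kw\|+\|\nabla_k^2w\|\lesssim\|\cL w\|.
\end{equation}
Now put $\rho_K=U+K\delta$ and $z=w/\rho_K$. Then
$$\cL z=\rho_K^{-1}\big(\cL w+2\nabla U\cdot\nabla z+z\Delta U\big).$$
We apply \eqref{scalar0} to $z$. The last two terms contribute $O((K\delta)^{-1}\|\nabla z\|)$, which is absorbed when $K$ is a large constant. Since $\rho\le\rho_K\le K\rho$, the Leibniz rule for $w=\rho_Kz$ gives \eqref{scalar}.
\end{proof}

In particular, the equation for $v$ in \eqref{red} gives
\begin{equation}\label{vest}
\delta^{-3}\|v\|+\delta^{-1}\|\rho^{-1}\nabla_kv\|+\|\rho^{-1}\nabla_k^2v\|\lesssim M.
\end{equation}
It therefore remains to estimate the pressure.

\subsection{Estimates of the normal velocity and the pressure}

Let $\phi=v\cdot\nabla U$. On $\p D$ we have $v=0$ and $\mathbf n\cdot\p_nv=\dv v=0$. Since $\nabla U=\lambda\mathbf n$ there,
\begin{equation}\label{clamp}
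\phi=0,\qquad\nabla\phi=0\qquad\text{on }\p D.
\end{equation}
We take the divergence of the equation for $v$ and add the equation for $d$. We also take the scalar product of the equation for $v$ with $\nabla U$. This yields
\begin{align}
&\Delta p-h+2\Lambda\phi=G:=g+\dv f,\label{peq}\\
&\cL\phi+\nabla U\cdot\nabla p=r:=f\cdot\nabla U-2\nabla^2U:\nabla v-v\cdot\nabla\Delta U.\label{phieq}
\end{align}
By \eqref{vest} and $\rho\ge\delta$,
\begin{equation}\label{rest}
\|\rho^{-1}G\|+\|\rho^{-1}\nabla_kr\|+\|\rho^{-2}r\|\lesssim M.
\end{equation}
The next lemma shows that $\phi$ is one derivative better than $v$.

\begin{lemma}\label{lemphi}
If $\delta$ is sufficiently small, then for all $k\ge0$,
\begin{align}
\delta^{-3}\|\nabla\phi\|+\|\rho^{-2}\nabla_k^2\phi\|&\lesssim M,\label{phiest}\\
\|\rho^{-1}(\Delta p-h)\|+\|\rho^{-2}\nabla U\cdot\nabla p\|&\lesssim M.\label{pgain}
\end{align}
\end{lemma}

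\begin{proof}
By \eqref{clamp}, the quotient $q=\phi/U$ is smooth and vanishes on $\p D$. We apply $\Delta_k$ to \eqref{phieq}. Since $\nabla h=k^2\nabla p$,
\begin{align*}
\Delta_k(\nabla U\cdot\nabla p)&=\nabla U\cdot\nabla(\Delta p-h)+2\nabla^2U:\nabla^2p+\nabla\Delta U\cdot\nabla p,\\
\Delta_k\cL\phi&=\Lambda\big(U\Delta_k\phi+2\nabla U\cdot\nabla\phi+\phi\Delta U\big)-\Delta_k^2\phi .
\end{align*}
After substituting \eqref{peq}, the terms $2\Lambda\nabla U\cdot\nabla\phi$ cancel. Using $U\Delta\phi-\phi\Delta U=\dv(U^2\nabla q)$, we find
\begin{equation}\label{OS}
\Delta_k^2\phi+\Lambda\big(k^2U^2q-\dv(U^2\nabla q)\big)=S,
\end{equation}
where
$$S=-\Delta_kr+\nabla U\cdot\nabla G+2\nabla^2U:\nabla^2p+\nabla\Delta U\cdot\nabla p+2\Lambda\phi\Delta U.$$
Integrating the first three terms by parts once, and using \eqref{vest} and \eqref{rest}, we have
\begin{equation}\label{Sest}
\Big|\int_DS\bar z\Big|\lesssim M\big(\|\rho\nabla_kz\|+\|z\|\big),\qquad z\in H^1_0(D).
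\end{equation}
We introduce
$$A_1=\delta^{-3}\big(\|\rho\nabla_kq\|+\|q\|\big),\qquad A_2=\delta^{-3/2}\|\sqrt U\nabla_k^2q\|,\qquad A_3=\delta^{-2}\|\nabla_kq\|.$$
Clearly $A_3\le A_1$. Applying \eqref{H1} to $\nabla_kq$ with $t=K\delta\le1$ gives
\begin{equation}\label{A3}
A_3\lesssim K^{-1}A_1+K^{1/2}A_2.
\end{equation}

First, we multiply \eqref{OS} by $\bar q$. We have $\Delta_k\phi=U\Delta_kq+2\nabla U\cdot\nabla q+q\Delta U$, which equals $2\lambda\p_nq$ on $\p D$. Put $J=\int_{\p D}\lambda|\p_nq|^2$. Integration by parts gives the following identities, the last three up to errors $O(\|\nabla_kq\|^2)$:
\begin{gather*}
\int_D\Delta_k^2\phi\,\bar q=\int_D\Delta_k\phi\,\Delta_k\bar q+2J,\\
2\re\int_D(\nabla U\cdot\nabla q)\Delta_k\bar q\simeq-J,\qquad\int_Dq\,\Delta U\,\Delta_k\bar q\simeq0,\\
\int_DU\big(|\Delta_kq|^2-|\nabla_k^2q|^2\big)\simeq-\re\int_D(\nabla U\cdot\nabla q)\Delta\bar q+\frac12\int_D\nabla U\cdot\nabla|\nabla q|^2\simeq\frac J2-\frac J2.
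\end{gather*}
Thus
$$\re\int_D\Delta_k^2\phi\,\bar q=\|\sqrt U\nabla_k^2q\|^2+J+O(\|\nabla_kq\|^2).$$
The convection term contributes $(\re\Lambda)\|U\nabla_kq\|^2\ge0$ to the real part. Multiplying by $\delta^{-3}$ and using \eqref{Sest}, we obtain
\begin{equation}\label{A2}
A_2^2\lesssim\delta A_1^2+MA_1.
\end{equation}

Next, we multiply \eqref{OS} by $\theta\bar q$, where $\theta=U/\rho$. Note that $\theta q$ and its gradient vanish on $\p D$, and that $|\nabla^j\theta|\lesssim\delta\rho^{-1-j}$ for $j=1,2$. By \eqref{H3},
\begin{equation}\label{second}
\|\rho^{-1/2}\nabla_k^2\phi\|+\|\rho^{1/2}\Delta_k(\theta q)\|\lesssim\|\sqrt U\nabla_k^2q\|+\delta^{-1/2}\|\nabla_kq\|=\delta^{3/2}(A_2+A_3).
\end{equation}
So the viscous term $\int_D\Delta_k\phi\,\Delta_k(\theta\bar q)$ is $O(\delta^3(A_2+A_3)^2)$. The convection term is
$$\Lambda\Big(\int_D\theta U^2|\nabla_kq|^2+O\big(\delta\|\nabla q\|\|q\|\big)\Big).$$
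Taking absolute values and using $A_3\le A_1$, we get
$$\delta^{-6}\int_D\theta U^2|\nabla_kq|^2\lesssim A_1A_3+A_2^2+MA_1.$$
Now $\rho^2\lesssim\theta U^2+\delta^2$. Moreover, $\|q\|\lesssim\|U\nabla q\|+\|\phi\|$ by \eqref{H1}, and $\delta^{-3}\|\phi\|\lesssim M$ by \eqref{vest}. Therefore
$$A_1^2\lesssim A_1A_3+A_2^2+MA_1+M^2.$$
Using \eqref{A3} with a large fixed $K$, we deduce $A_1^2\lesssim A_2^2+M^2$. Together with \eqref{A2}, this gives $A_1+A_2+A_3\lesssim M$ for small $\delta$.

Estimate \eqref{phiest} now follows from $\phi=Uq$ and \eqref{second}. Finally, \eqref{pgain} follows from \eqref{peq}--\eqref{rest} and \eqref{phiest}, because $|\Lambda|\|\rho^{-1}\phi\|\le A_1$.
\end{proof}

We now use \eqref{pgain} to bound the full pressure gradient by the pressure itself.

\begin{lemma}
Let $\delta$ be sufficiently small. If $k\ge1$ and $p=h/k^2$, then
\begin{equation}\label{Ga1}
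N^2\lesssim M\|\rho^{-1}p\|+\delta^2M^2.
\end{equation}
If $k<1$, then for any choice of the additive constant in $p$,
\begin{equation}\label{Ga2}
N^2\lesssim M\|\rho^{-1}p\|+\|\rho^{-1}h\|^2+\delta^2M^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa=k$ in the first case and $\kappa=0$ in the second. In both cases $\|\rho^{-1}\Delta_\kappa p\|\lesssim M$ by \eqref{pgain}. It suffices to show
\begin{equation}\label{Ga}
\|\rho^{-1}\nabla_\kappa p\|^2\lesssim M\|\rho^{-1}p\|+\delta^2M^2.
\end{equation}
Multiplying $\Delta_\kappa p$ by $U\rho^{-3}\bar p$ and using \eqref{pgain}, we have
\begin{equation}\label{outer}
\int_DU\rho^{-3}|\nabla_\kappa p|^2\lesssim\int_D\rho^{-2}|p||\Delta_\kappa p|+\rho^{-3}|p||\nabla U\cdot\nabla p|\lesssim M\|\rho^{-1}p\|.
\end{equation}
This controls the region $U\ge\delta$. For the remaining region we use Rellich's identity
$$\int_D(\dv X)|\nabla_\kappa p|^2=2\re\int_D\sum_{i,j}\p_iX_j\,\p_ip\,\p_j\bar p+(X\cdot\nabla\bar p)\Delta_\kappa p,$$
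valid for real vector fields $X$ vanishing on $\p D$. Take $X=\vartheta(U)\nabla U$, where $\vartheta(t)=t$ for $t\le\delta$, $\vartheta(t)=0$ for $t\ge2\delta$, and $|\vartheta'|\lesssim1$. Then $\p_iX_j=\vartheta'\p_iU\p_jU+O(\delta)$. On $\{U<2\delta\}$, the $L^2$ norms of $\nabla U\cdot\nabla p$ and $\Delta_\kappa p$ are $O(\delta^2M)$ and $O(\delta M)$. Hence
$$\int_{U<\delta}|\nabla_\kappa p|^2\lesssim\int_{\delta<U<2\delta}|\nabla_\kappa p|^2+\delta\int_{U<2\delta}|\nabla_\kappa p|^2+\delta^4M^2.$$
Dividing by $\delta^2$ and using \eqref{outer}, we obtain \eqref{Ga}.
\end{proof}

\subsection{The weak boundary layer}

The following lemma treats the limit equations in the wall layer. When $\lambda$ is not constant, the normal velocity is coupled to the velocity along $\p D$. A change of unknown removes this coupling.

\begin{lemma}\label{layer}
Let $|\eta|=1$, $\re\eta\ge0$, $a(s)=\eta\lambda(s)$, $\Pi\in H^1(\p D)$ and $H\in L^2(\p D)$. Let $w,\varphi$ be functions of $(s,Y)\in\p D\times(0,\infty)$ such that $w,\varphi_Y\in L^2$, $w_Y$ and $\varphi_{YY}$ are square integrable on bounded sets, and $w=\varphi=\varphi_Y=0$ on $Y=0$. Assume that, in the sense of distributions,
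\begin{align}
&w_{YY}=aYw+\Pi',\label{L1}\\
&\mathcal T\varphi+2\lambda'w_{YY}+\lambda'\Pi'=\lambda(\Pi''-H),\qquad\mathcal T\varphi:=a(Y\varphi_Y-\varphi)-\varphi_{YYY}.\label{L2}
\end{align}
Then
\begin{equation}\label{walleq}
(\lambda^{-3/2}\Pi')'=\lambda^{-3/2}H\qquad\text{on }\p D.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{L1} and its derivative in $Y$,
$$\mathcal T(Yw)=aY^2w_Y-Yw_{YYY}-3w_{YY}=-aYw-3w_{YY}=\Pi'-4w_{YY}.$$
Therefore $\psi=\varphi-\frac12\lambda'Yw$ satisfies
\begin{equation}\label{psi}
\mathcal T\psi=\lambda(\Pi''-H)-\tfrac32\lambda'\Pi',\qquad\psi=\psi_Y=0\ \text{ on }Y=0.
\end{equation}
The right side does not depend on $Y$. Differentiating, we see that for almost every $s$ the function $\zeta=\psi_{YY}$ solves Airy's equation $\zeta_{YY}=aY\zeta$.

Put $z=a^{1/3}Y$, so that $|\arg z|\le\pi/6$. We use the following facts on these rays; see \cite[Chapter 11]{Ol}. The function $\mathrm{Ai}$ decays faster than any exponential and has integral $1/3$. The function $\mathrm{Bi}$ and its primitive grow faster than any exponential. Scorer's function $\mathrm{Gi}$, which solves $\mathrm{Gi}''-z\,\mathrm{Gi}=-1/\pi$, equals $(\pi z)^{-1}+O(z^{-4})$, and this expansion may be differentiated.

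Since $w(s,\cdot)\in L^2$ solves \eqref{L1}, it is a combination of $\mathrm{Ai}(z)$ and $\mathrm{Gi}(z)$. Hence $(Yw)_Y=O(Y^{-4})$, and $\psi_Y(s,\cdot)\in L^2(0,\infty)$. On the other hand, $\psi_Y=\int_0^Y\zeta$ with $\zeta=c_1\mathrm{Ai}(z)+c_2\mathrm{Bi}(z)$. This forces $c_2=0$, and then $c_1=0$. Thus $\psi=0$, and \eqref{psi} becomes \eqref{walleq}.
\end{proof}

\subsection{Proof of Theorem \ref{large}}

By \eqref{vest}, it suffices to prove $N\lesssim\cF$. If this fails, there is a sequence of solutions, whose index we suppress, with
$$\delta\to0,\qquad N=1,\qquad\cF\to0,\qquad\delta^3\Lambda\to\eta.$$
For $k\ge1$ and $p=h/k^2$ we have $\|\rho^{-1}p\|\le2/k$. So \eqref{Ga1} shows that $k$ is bounded, and we may assume $k\to k_*\ge k_0$. We pass to further subsequences without comment.

If $k_*>0$, we take $p=h/k^2$. If $k_*=0$, then $\p D$ is connected, and we normalize $\int_{\p D}p=0$. In this case the Poincar\'e inequality in the variables $(s,n/\delta)\in\p D\times(0,1)$ gives $|p|_{\p D}\lesssim\delta^{1/2}$, and we may apply \eqref{H2}. In both cases,
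\begin{equation}\label{bdd}
\rho^{-1}p,\quad\rho^{-1}\nabla p,\quad\rho^{-1}h,\quad\rho^{-1}\nabla h\quad\text{are bounded in }L^2(D).
\end{equation}

\noindent Step I: The limit in the interior.

By \eqref{bdd} and \eqref{vest}, we have $p\to p_*$ and $h\to h_*$ weakly in $H^1$ and strongly in $L^2$, and $\Lambda v\rightharpoonup v_*$ in $L^2$. Moreover, $p_*/U$, $\nabla p_*/U$ and $h_*/U$ belong to $L^2$. In particular $p_*,h_*\in H^1_0$, so the constant $h_*-k_*^2p_*$ is zero. The equation for $v$ and \eqref{peq} give
$$Uv_*+\nabla p_*=0,\qquad\Delta p_*-k_*^2p_*+2v_*\cdot\nabla U=0,$$
that is, $\dv(U^{-2}\nabla p_*)=k_*^2U^{-2}p_*$. We multiply by $\bar p_*$ times a cut-off function which vanishes for $U<t$ and equals one for $U>2t$. The cut-off error is bounded by $C\int_{U<2t}U^{-3}|p_*||\nabla p_*|$, which tends to zero with $t$ by \eqref{H3}. Hence $p_*=0$, and
\begin{equation}\label{int0}
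\|p\|+\|h\|\to0.
\end{equation}

\noindent Step II: The limit in the layer.

Put $Y=n/\delta$, and regard
$$\hat p=\delta^{-\frac12}p,\quad\hat h=\delta^{-\frac12}h,\quad\hat v=\delta^{-\frac52}v,\quad\hat\phi=\delta^{-\frac72}\phi,\quad\hat m=\delta^{-\frac32}\nabla U\cdot\nabla p$$
as functions of $(s,Y)$ for $Y<c/\delta$. By \eqref{vest} and \eqref{phiest}, $\hat v$ and $\hat\phi_Y$ are bounded in $L^2(ds\,dY)$. By \eqref{vest}, Lemma \ref{lemphi} and \eqref{bdd}, the functions $\hat v_Y$, $\hat\phi_{YY}$ and $\hat m$ are bounded in $L^2$ on each bounded set. On such sets $\hat p$ and $\hat h$ are bounded in $H^1$, and their $Y$-derivatives are $O(\delta)$ in $L^2$.

Consequently $\hat p\to\Pi(s)$ and $\hat h\to H(s)$ weakly in $H^1$ on bounded sets, and their traces on $Y=0$ converge strongly in $L^2(\p D)$. Also $\hat\phi\rightharpoonup\varphi$ and $\hat m\rightharpoonup m$. Since $\hat v\cdot\nabla U=\delta\hat\phi\to0$, we have $\hat v\rightharpoonup w\boldsymbol\tau$ with a scalar $w$. The limits have the integrability and boundary values required in Lemma \ref{layer}.

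We now pass to the limit in the equations. All rescaled coefficients converge in $C^\infty$ on bounded sets. In particular, $\delta^2\cL\to aY-\p_Y^2$ with $a=\eta\lambda$. The rescaled data tend to zero in $L^2(ds\,dY)$ because $\cF\to0$.

The tangential component of the equation for $v$, multiplied by $\delta^{-1/2}$, gives \eqref{L1}. By \eqref{collar}, $\delta^{-3/2}\nabla^2U:\nabla v\to\lambda'w_Y$. So \eqref{phieq}, multiplied by $\delta^{-3/2}$, gives
\begin{equation}\label{lim1}
aY\varphi-\varphi_{YY}+m+2\lambda'w_Y=0.
\end{equation}
Again by \eqref{collar}, $\delta^{-3/2}\p_np\to(m-\lambda'Y\Pi')/\lambda$. So \eqref{peq}, multiplied by $\delta^{-1/2}$, gives
\begin{equation}\label{lim2}
\Pi''+\lambda^{-1}(m_Y-\lambda'\Pi')-H+2\eta\varphi=0.
\end{equation}
Differentiating \eqref{lim1} in $Y$ and eliminating $m_Y$ by \eqref{lim2}, we obtain \eqref{L2}. Thus \eqref{walleq} holds.

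If $k_*>0$, then $H=k_*^2\Pi$, and multiplying \eqref{walleq} by $\overline\Pi$ shows that $\Pi=H=0$. If $k_*=0$, then $H$ is constant because $\nabla h=k^2\nabla p$. Integrating \eqref{walleq} gives $H=0$. Then $\Pi$ is constant, and it vanishes by our normalization. In both cases
\begin{equation}\label{wall0}
\delta^{-1/2}\big(|p|_{\p D}+|h|_{\p D}\big)\to0.
\end{equation}

Finally, we insert \eqref{bdd}, \eqref{int0} and \eqref{wall0} into \eqref{H2}, pass to the limit, and let $t\to0$. This gives $\|\rho^{-1}p\|+\|\rho^{-1}h\|\to0$. By \eqref{Ga1} and \eqref{Ga2} we get $N\to0$, a contradiction. \qed

\section{Existence and estimates of solutions to the linearized system}

In this section we treat bounded $\Lambda$, and then solve \eqref{mode} for all $k>0$. To write \eqref{red} as an operator equation, we take $\int_Dp=0$, $h=k^2p+c$ with $c\in\mathbb C$, and $d=-\dv v$. Define the Hilbert spaces
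\begin{align*}
\mathcal H_1&=\Big\{(v,p,c)\in(H^3\cap H^1_0)^2\times H^2\times\mathbb C\ \Big|\ \dv v\in H^1_0,\ \int_Dp=0\Big\},\\
\mathcal H_0&=L^2\times(H^1)^2,
\end{align*}
and let $T(\Lambda,k):\mathcal H_1\to\mathcal H_0$ map $(v,p,c)$ to the pair $(g,f)$ in \eqref{red}. This operator is a polynomial in $(\Lambda,k)$, so it is defined on all of $\mathbb C^2$. The main result of this section is the following.

\begin{theorem}\label{finite}
There are only finitely many $(\beta,k)\in\mathbb R\times[k_0,\infty)$ for which $T(i\beta,k)$ is not invertible. If $D$ is simply connected, there are $k_1,m_0>0$ such that
\begin{equation}\label{Tpoly}
\|T(i\beta,k)^{-1}\|_{\mathcal H_0\to\mathcal H_1}\lesssim k^{-m_0}\qquad\text{for }|\beta|\le\Lambda_*,\ \ 0<k\le k_1.
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{finite}}

We recall the properties of Carleman's determinant $\det_2(I+K)$ of a Hilbert-Schmidt operator $K$; see \cite[Chapter 9]{Si} and \cite[Section XI.6]{DS}. It is holomorphic in $K$, and it vanishes exactly when $I+K$ is not invertible. Moreover, $\det_2(I+K)\,(I+K)^{-1}$ is bounded in operator norm when $K$ is bounded in Hilbert-Schmidt norm.

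\begin{lemma}\label{det}
There is an entire function $\mathfrak D$ on $\mathbb C^2$ which vanishes exactly where $T$ is not invertible, such that $\mathfrak D\,T^{-1}$ is bounded on bounded sets. For real $k\ge k_0$ it has the following properties:

{\rm(a)} $\mathfrak D(\overline\Lambda,k)=\overline{\mathfrak D(\Lambda,k)}$;

{\rm(b)} $\mathfrak D(\Lambda,k)\ne0$ if $\re\Lambda\ge0$ and $|\Lambda|\ge\Lambda_*$;

{\rm(c)} $\mathfrak D(\Lambda,k)\neq0$ if $|\Lambda|\le\Lambda_*$ and $k$ is sufficiently large.
\end{lemma}

\begin{proof}
The operator $T_0=T(0,0)$ is invertible. Indeed, the problem $-\Delta d=g+c$, $d|_{\p D}=0$, $\int_Dd=0$ determines $d\in H^2$ and $c$ uniquely. Then the Stokes problem $-\Delta v+\nabla p=f$, $\dv v=-d$, $v|_{\p D}=0$ determines $(v,p)\in H^3\times H^2$; see \cite[Chapter IV]{Ga}.

The difference $T-T_0$ is a polynomial in $(\Lambda,k)$ whose coefficients map $\mathcal H_1$ boundedly into $H^2\times(H^3)^2$. The imbedding of this space into $\mathcal H_0$ loses two derivatives in two dimensions, so it is Hilbert-Schmidt. We define $\mathfrak D=\det_2(TT_0^{-1})$. Note that $T$ is invertible as soon as it is injective, and that its kernel consists of smooth functions by elliptic regularity.

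Property (a) holds because the coefficients are real, and (b) follows from Theorem \ref{large}. For (c), consider an element of the kernel. Multiply the first equation of \eqref{red} by $\bar d/k^2$ and the second by $\bar v$, and add. The pressure terms cancel, and for $k\ge1$ we get
$$k^2\big(\|d/k\|^2+\|v\|^2\big)\lesssim\Lambda_*\big(\|d/k\|^2+\|v\|^2\big).$$
So the kernel is trivial for large $k$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{finite}.} Let
$$Z=\{k\in[k_0,\infty)\ |\ \mathfrak D(\Lambda,k)=\mathfrak D(-\Lambda,k)=0\ \text{ for some }\Lambda\in\mathbb C\}.$$
One of the numbers $\pm\Lambda$ lies in the closed right half plane. So by (b), every $\Lambda$ in this definition satisfies $|\Lambda|<\Lambda_*$. By (c), the set $Z$ is bounded.

Fix $k_2\in[k_0,\infty)$. By (b), $\mathfrak D(\cdot,k_2)$ is not identically zero. Choose $r_0>\Lambda_*$ such that it has no zero on $|\Lambda|=r_0$. For complex $k$ near $k_2$, the function $\mathfrak D(\cdot,k)$ then has a fixed number $l$ of zeros $\Lambda_1(k),\dots,\Lambda_l(k)$ in $|\Lambda|<r_0$, counted with multiplicity. By the argument principle, their symmetric polynomials are holomorphic in $k$. In particular, so is
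$$Q(k)=\prod_{i,j=1}^l\big(\Lambda_i(k)+\Lambda_j(k)\big),$$
where $Q=1$ if $l=0$. A real $k\ge k_0$ near $k_2$ belongs to $Z$ if and only if $Q(k)=0$.

If $k_2$ is an accumulation point of $Z$, then $Q\equiv0$, and $Z$ contains a neighborhood of $k_2$ in $[k_0,\infty)$. Thus the set of accumulation points of $Z$ is open and closed in $[k_0,\infty)$. Being bounded, it is empty. Hence $Z$ is finite.

If $\mathfrak D(i\beta,k)=0$ with $\beta$ real and $k\ge k_0$, then $k\in Z$ by (a), and $|\beta|<\Lambda_*$. For each such $k$ there are finitely many $\beta$, since $\mathfrak D(\cdot,k)$ is a nonzero entire function. This proves the first assertion.

Now let $k_0=0$ and take $k_2=0$. Since $Q\not\equiv0$, we have $|Q(k)|\gtrsim k^{m_1}$ for some $m_1$ and all small $k>0$. By (a), each number $2\re\Lambda_j=\Lambda_j+\overline{\Lambda_j}$ is a factor of $Q$, and the other factors are bounded. Therefore
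$$|i\beta-\Lambda_j|\ge|\re\Lambda_j|\gtrsim k^{m_1}.$$
The quotient $\mathfrak D(\Lambda,k)/\prod_j(\Lambda-\Lambda_j)$ has no zeros in $|\Lambda|\le r_0$. It is bounded away from zero on $|\Lambda|=r_0$, uniformly for small $k$, and hence also inside by the maximum principle. We conclude that $|\mathfrak D(i\beta,k)|\gtrsim k^{lm_1}$ for $|\beta|\le\Lambda_*$, and \eqref{Tpoly} follows from Lemma \ref{det}. \qed

\subsection{Estimates of the Fourier modes}

We define the exceptional set by
\begin{equation}\label{defE}
\cE=\{\va>0\ |\ T(ik/\va,k)\ \text{is not invertible for some }k>0\}.
\end{equation}
Equivalently, $\va\in\cE$ if \eqref{mode} with zero data has a nonzero solution for some $k>0$.

\begin{lemma}\label{modes}
The set $\cE$ has the finiteness properties stated in Theorem \ref{main1}. If $\va\notin\cE$, then for all $k>0$ and $\bF=(F_1,F')\in H^1(D)^3$, the system \eqref{mode} has a unique solution, and $\bu=(u,v)$ satisfies
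\begin{equation}\label{modeest}
\|\nabla_k\bu\|\le C(\va)\|\bF\|_{H^1(D)}
\end{equation}
with $C(\va)$ independent of $k$. If $D$ is simply connected, then $C(\va)$ is at most a fixed power of $R$ for small $\va$.
\end{lemma}

\begin{proof}
The real part of the energy identity for \eqref{mode} gives
\begin{equation}\label{energy}
\|\nabla_k\bu\|^2\lesssim R\|u\|\|v\|+\|\bF\|\|\bu\|.
\end{equation}
So it suffices to bound $\|\bu\|$. If $k^2\ge C_1(1+R)$ with $C_1$ large, then \eqref{energy} gives $\|\bu\|\lesssim\|\bF\|$.

If $k(1+R)\le c_1$ with $c_1$ small, the $H^1$ estimate for the Stokes problem with $\dv v=-iku$ gives
$$\|v\|_{H^1}\lesssim\|F'\|+(kR+k^2)\|v\|+k\|u\|,\qquad\text{so that}\qquad\|v\|\lesssim\|F'\|+k\|u\|.$$
Inserting this into \eqref{energy} and using the Poincar\'e inequality, we obtain $\|\bu\|\lesssim(1+R)\|\bF\|$. In both ranges $T(ikR,k)$ is thus injective, and hence invertible.

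If $D$ is simply connected, $\cE$ is finite by Theorem \ref{finite}, because $\va=k/\beta$. For general $D$ and $\va\ge\va_1$, only $k\ge c_1/(1+1/\va_1)$ can occur in \eqref{defE}. Taking this number as $k_0$, we see that $\cE\cap[\va_1,\infty)$ is finite.

It remains to consider the compact range
\begin{equation}\label{range}
c_1(1+R)^{-1}\le k\le C_1^{1/2}(1+R)^{1/2}.
\end{equation}
For $\va\notin\cE$, the operator $T(ikR,k)^{-1}$ is continuous in $k$, and hence bounded on this range. Since $g=ikF_1$ and $u=ik^{-1}\dv v$, we obtain \eqref{modeest}.

Finally, let $D$ be simply connected and $R$ large. When $kR\ge\Lambda_*$ we use \eqref{largeest}, which extends to data in $\mathcal H_0$ by density. When $kR\le\Lambda_*$ we have $k\le k_1$, and we use \eqref{Tpoly}. By \eqref{range}, all powers of $k$, $k^{-1}$ and $\delta^{-1}$ in these estimates are bounded by fixed powers of $R$.
\end{proof}

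\section{Proof of the main theorems}

We return to real vector fields in $\Omega$. Let $b(\bu_1,\bu_2,\bw)=\int_\Omega(\bu_1\cdot\nabla\bu_2)\cdot\bw$. Summing the Sobolev inequality over unit segments of the pipe, we have
\begin{equation}\label{tri}
|b(\bu_1,\bu_2,\bw)|+|b(\bu_2,\bu_1,\bw)|\lesssim\sup_t[\bu_1]_t\,\|\bu_2\|_{H^1}\|\bw\|_{H^1}.
\end{equation}
The same bound holds on any segment of length at least one.

We also need a divergence free cut-off. Let $\mathcal B$ be Bogovskii's operator in $D$. It maps $L^2$ functions of mean zero boundedly into $H^1_0(D)^2$, and $\dv\mathcal Bu=u$; see \cite[Chapter III]{Ga}. Let $\bu=(u,v)$ be divergence free, of zero flux, and zero on the wall. For a smooth function $\chi(x)$, the field
$$\mathcal C_\chi\bu=\big(\chi u,\ \chi v-\chi'\,\mathcal Bu(x,\cdot)\big)$$
has the same three properties. Since $\mathcal B$ commutes with $\p_x$, this operation preserves $H^1$ regularity. In particular, fields of bounded support are dense in $\cX$.

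\bigskip
\noindent\textbf{Proof of Theorem \ref{main1}.} The set $\cE$ is given by \eqref{defE}, and its finiteness properties were proved in Lemma \ref{modes}. Let $\va\notin\cE$. The Stokes operator $\mathcal S:\cX\to\cX'$ is an isomorphism by the Lax-Milgram theorem, and $\cA=\mathcal S+RB$. Summing the local Stokes estimates \cite[Chapter IV]{Ga} over unit segments, we see that $L^2$ data give a velocity in $H^2(\Omega)$ and a pressure gradient in $L^2(\Omega)$, with the corresponding bound.

If $\cA\bu=0$, then $B\bu\in L^2$, and this regularity allows us to take the Fourier transform in $x$. For almost every $k>0$ we obtain a solution of \eqref{mode} with zero data. Hence $\bu=0$.

If $\bF\in H^1(\Omega)$, we solve \eqref{mode} for each $k>0$ by Lemma \ref{modes}, and for $k<0$ by conjugation. The solution operators are continuous in $k\ne0$. By \eqref{modeest} and Plancherel's theorem we obtain $\bu\in\cX$ with $\cA\bu=\bF$ and $\|\bu\|_\cX\lesssim C(\va)\|\bF\|_{H^1(\Omega)}$.

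For general $\bF\in\cX'$, put $\bu_1=\mathcal S^{-1}\bF$ and $\bu_2=-R\,\mathcal S^{-1}B\bu_1\in H^2(\Omega)$. Then
$$\cA(\bu_1+\bu_2)=\bF+R\,B\bu_2,\qquad\|R\,B\bu_2\|_{H^1(\Omega)}\lesssim R^2\|\bF\|_{\cX'}.$$
The last term is removed by the previous case. This proves the invertibility, and \eqref{poly} follows from the last assertion of Lemma \ref{modes}. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{main2}.} Equation \eqref{rem} is the fixed point problem
$$\bu=R\,\cA^{-1}\big(\mathbf g^\va-b(\bu,\bu,\cdot)\big).$$
By \eqref{tri}, the right side has Lipschitz constant at most $C\Gamma_\va^2\sigma_\va=C\alpha_0$ on the ball of radius $2\Gamma_\va\sigma_\va$ in $\cX$. Its value at $0$ has norm at most $\Gamma_\va\|\mathbf g^\va\|_{\cX'}$. For $C\alpha_0\le1/2$ the result follows from the contraction mapping principle and $\Gamma_\va\ge1/\va$. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{main3}.} The field $\bu=\bu^\va-\bU$ has zero flux. Put $\mu(t)=\sup_{t'\ge t}[\bu]_{t'}$. For $\ell\ge1$, choose $\chi$ supported in $(t,t+3\ell)$ and equal to one on $[t+\ell,t+2\ell]$, with $|\chi^{(j)}|\lesssim\ell^{-j}$ for $j\le2$. The $H^1$ norm of $\bu$ over the support of $\chi$ is $O(\ell^{1/2}\mu(t))$.

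Let $\bw\in\cX$. Each term in the difference between $\langle\cA\mathcal C_\chi\bu,\bw\rangle$ and $\langle\cA\bu,\mathcal C_\chi\bw\rangle$ contains a derivative of $\chi$, and at most one derivative of each of $\bu$ and $\bw$. So this difference is $O((1+R)\ell^{-1/2}\mu(t)\|\bw\|_\cX)$. By \eqref{rem} and \eqref{tri},
$$|\langle\cA\bu,\mathcal C_\chi\bw\rangle|=R\,|b(\bu,\bu,\mathcal C_\chi\bw)|\lesssim R\,\ell^{1/2}\mu(t)^2\|\bw\|_\cX.$$
We apply Theorem \ref{main1} to $\mathcal C_\chi\bu$, which equals $\bu$ on $[t+\ell,t+2\ell]\times D$. Doing the same for every $t'\ge t$, we obtain
$$\mu(t+\ell)\le C_2\Gamma_\va\big(\ell^{-1/2}\mu(t)+\ell^{1/2}\mu(t)^2\big)$$
with a constant $C_2\ge1$. Take $\ell^{1/2}=4C_2\Gamma_\va$ and $\alpha_0\le(4C_2)^{-2}$. Since $\mu(t)\le\sigma_\va$, it follows that
$$\mu(t+\ell)\le\tfrac12\mu(t).$$
This proves (ii) for $x>0$. The argument does not use the direction of the flow, so it also applies for $x<0$. In case (i) the inequality holds for all real $t$. Thus $\mu(t)\le2^{-j}\mu(t-j\ell)\le2^{-j}\sigma_\va$ for every $j$, and $\bu=0$. \qed

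\bigskip
\noindent\textbf{Proof of Theorem \ref{main4}.} For small $\alpha_0$, the map $\Theta$ is a diffeomorphism onto its image. We identify a field $\bu$ on $\Omega$ with its Piola transform
$$\big((\det\nabla\Theta)^{-1}\nabla\Theta\,\bu\big)\circ\Theta^{-1}$$
on $\Theta(\Omega)$. This preserves the divergence free condition, the flux and the no-slip condition. The equations, divided by $\va$, become
$$\mathcal N(\bu^\va;\bw):=a_\Theta(\bu^\va,\bw)+R\,b_\Theta(\bu^\va,\bu^\va,\bw)=0$$
for all $\bw\in\cX$ of bounded support. Here $a_\Theta$ and $b_\Theta$ are the transformed Dirichlet and convection forms. Their coefficients, including those of lower order, differ from the original ones by $O(\sigma_\va)$.

Let $(U_\pm(y),0)$ correspond to the Poiseuille flows of flux $\int_DU$ in the two ends. Comparing the weak formulations of the Dirichlet problems, we have $\|U_\pm-U\|_{H^1(D)}\lesssim\sigma_\va$, and also $\int_D(U_\pm-U)=0$. Choose fixed smooth functions $\chi_\pm$ with $\chi_\pm=1$ for $\pm x\ge1$ and $\chi_\pm=0$ for $\pm x\le0$, and put
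$$\bu_s=\bU+\sum_\pm\mathcal C_{\chi_\pm}(U_\pm-U,0).$$
Then $\sup_t[\bu_s-\bU]_t\lesssim\sigma_\va$, and $\bu_s$ is an exact solution for $|x|\ge1$.

Let $\chi_0$ equal one on $[-1,1]$ and vanish outside $[-2,2]$. Since $\bw-\mathcal C_{\chi_0}\bw$ is supported in the ends and has zero flux, we have $\mathcal N(\bu_s;\bw)=\mathcal N(\bu_s;\mathcal C_{\chi_0}\bw)$. The corresponding expression for $\bU$ in the straight pipe vanishes. Therefore
$$|\mathcal N(\bu_s;\bw)|\lesssim(1+R)\sigma_\va\|\bw\|_\cX.$$
Writing $\bu^\va=\bu_s+\bu$ with $\bu\in\cX$ and using \eqref{tri}, we arrive at
$$\cA\bu=\bF_0+\mathcal K\bu-R\,b_\Theta(\bu,\bu,\cdot),\qquad\|\bF_0\|_{\cX'}+\|\mathcal K\|_{\cX\to\cX'}\lesssim(1+R)\sigma_\va.$$
After applying $\cA^{-1}$, the right side has norm at most $C_3\Gamma_\va\sigma_\va$ at $\bu=0$. On the ball of radius $2C_3\Gamma_\va\sigma_\va$ its Lipschitz constant is $O(\Gamma_\va^2\sigma_\va)=O(\alpha_0)$. For small $\alpha_0$ the contraction mapping principle gives a solution $\bu\in\cX$. Since $\bu_s$ is the Poiseuille flow in each end, the proof is complete. \qed

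\end{document}
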